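\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Claim}[Thm]{Claim}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}

\newcommand{\Cs}{C^{\ast}}
\newcommand{\Ea}{\mathcal{E}_{\alpha}}
\newcommand{\Eb}{\mathcal{E}_{\beta}}
\newcommand{\Era}{\mathcal{E}^r_{\alpha}}
\newcommand{\Erb}{\mathcal{E}^r_{\beta}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ovt}{\mathbin{\bar{\otimes}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Germ}{\operatorname{Germ}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\term}[1]{\underline{\textbf{#1}}}

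\begin{document}

\title{On Group Endomorphisms which are Determined by their $\Cs$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A pure endomorphism $\alpha$ of a discrete group $G$, with $1<[G:\alpha(G)]<\infty$, gives rise to a simple purely infinite $\Cs$-algebra on $l^2(G)$. We construct continuum many pairs $(G,\alpha)$ for which this algebra determines $G$, and determines $\alpha$ up to an inner automorphism, among all injective endomorphisms of finite index of all countable groups. Isomorphisms are not assumed to respect a Cartan subalgebra, a state or the gauge action. The algebras remain pairwise non-isomorphic after tensoring with $O_2$.
\end{abstract}

{\narrower\noindent 2020 Mathematics Subject Classification: 46L55, 46L36, 37A20\par}

\section{Introduction}

The self-coverings of the circle and the one-sided full shifts are dual to injective endomorphisms of discrete groups. Starting from these examples, Hirshberg \cite{hirshberg} associated to an injective endomorphism $\alpha:G\to G$ the $\Cs$-algebra generated on $l^2(G)$ by the left translations and the isometry $\xi_h\mapsto\xi_{\alpha(h)}$. He proved that it is simple for a class of endomorphisms of amenable groups, and computed its $K$-theory in examples. We ask how much of the pair $(G,\alpha)$ can be read off from this algebra.

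For amenable groups the answer is very little. The algebra of a pure endomorphism is then a Kirchberg algebra satisfying the UCT (\cite{cv}, \cite{vieira}, \cite{stammeier}), so it contains no more information than its $K$-theory. Already in \cite{hirshberg}, the shifts over all finite groups of order $n$ give the same algebra $O_n$. Bruce and Li \cite{bl} proved rigidity theorems for endomorphisms of abelian groups, but these concern the underlying groupoids, that is, isomorphisms which preserve a Cartan subalgebra.

We show that for non-amenable groups the algebra alone can remember the whole pair. Superrigidity theorems for reduced $\Cs$-algebras of non-amenable groups, beginning with \cite{ci}, use the uniqueness of the trace to pass to a von Neumann algebra. Our algebras have no trace, and we do not know of an earlier superrigidity theorem in this situation. The closest work is that of Moradi \cite{moradi}, who distinguishes certain purely infinite simple algebras from their opposites by means of Skandalis' ideal of compact operators in a maximal tensor product \cite{skandalis}. An ideal of compact operators will be used here as well, to single out a type III representation.

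\textbf{Throughout, a pair $(G,\alpha)$ consists of a countable group and an injective endomorphism whose index $d=[G:\alpha(G)]$ satisfies $1<d<\infty$.}

\begin{Def}
Following \cite{hirshberg}, $\alpha$ is \term{pure} if $\bigcap_n\alpha^n(G)=\{1\}$. Two pairs $(G,\alpha)$ and $(H,\beta)$ are \term{equivalent} if there are an isomorphism $\psi:G\to H$ and $h\in H$ such that $\psi\alpha\psi^{-1}=\Ad h\circ\beta$.
\end{Def}

Hirshberg's universal algebra $\Ea$ is generated by a unitary representation $\delta$ of $G$ and an isometry $S$, subject to:
\begin{enumerate}
\item $S\delta_g=\delta_{\alpha(g)}S$ for all $g\in G$;
\item $S^*\delta_gS=0$ whenever $g\notin\alpha(G)$;
\item $\sum_{g\in G/\alpha(G)}\delta_gSS^*\delta_g^*=1$.
\end{enumerate}
It has a reduced quotient $\Era$, defined in Section \ref{s:red}. For pure $\alpha$ this quotient is the algebra on $l^2(G)$ described above, and it is simple and purely infinite.

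\begin{Thm}\label{main}
There is a family of continuum many inequivalent pairs $(G,\alpha)$, with $\alpha$ pure, such that for each of them and for every pair $(H,\beta)$ the following are equivalent.
\begin{enumerate}
\item[(a)] $(G,\alpha)$ and $(H,\beta)$ are equivalent.
\item[(b)] $\Era\cong\Erb$.
\item[(c)] $\Era\otimes\K\cong\Erb\otimes\K$.
\end{enumerate}
If $\beta$ is pure, they are also equivalent to $\Ea\cong\Eb$. If $(H,\beta)$ has spectral gap (Definition \ref{gap}), as all members of the family do, they are also equivalent to $\Era\otimes O_2\cong\Erb\otimes O_2$.
\end{Thm}

The proof goes through three general theorems. Theorem \ref{closure} recovers a type III factor from the $\Cs$-algebra, for every pure pair with spectral gap whose group is weakly amenable. Theorem \ref{oe} recovers an orbit equivalence relation from the factor, and Theorem \ref{conj} recovers a group action from the relation. The pairs themselves are constructed in Section \ref{s:ex}, inside a cocompact lattice of $Sp(4,1)$.

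\section{The Reduced Algebra}\label{s:red}

The crossed product description below is standard (cf.\ \cite{cv}, \cite{vieira}, \cite{stammeier}). We include the proofs we need, since our groups are not amenable.

Let $\Gamma=\langle G,t\;|\;tgt^{-1}=\alpha(g)\rangle$. Let $\chi:\Gamma\to\Z$ be given by $\chi(t)=1$ and $\chi(G)=0$, and put $\vec G=\ker\chi=\bigcup_nt^{-n}Gt^n$. Set
\[ X=\varprojlim G/\alpha^n(G)\;\subseteq\;\vec X=\varprojlim\vec G/\alpha^n(G). \]
$\Gamma$ acts on the locally compact space $\vec X$, with $\vec G$ acting by translation and $t$ by conjugation. The point $o$ given by the identity cosets is fixed by $t$. The stabilizer of the compact open set $X$ is $G$. The closure $\bar G$ of the image of $G$ in the homeomorphism group of $X$ is profinite and transitive.

We call the sets $\gamma X$, $\gamma\in\Gamma$, \emph{balls}. They form a basis for the topology, any two are nested or disjoint, and $\gamma X$ is the disjoint union of the $d$ balls $\gamma gtX$, $g\in G$. Let $\mu$ be the measure with $\mu(\gamma X)=d^{-\chi(\gamma)}$.

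\textbf{Notation:} $\vec M_\alpha=L^\infty(\vec X,\mu)\rtimes\Gamma$ and $\vec N_\alpha=L^\infty(\vec X,\mu)\rtimes\vec G$, with canonical unitaries $u_\gamma$, and
\[ \Era=1_X\big(C_0(\vec X)\rtimes_r\Gamma\big)1_X,\qquad M_\alpha=1_X\vec M_\alpha1_X,\qquad N_\alpha=1_X\vec N_\alpha1_X=L^\infty(X)\rtimes G. \]
For a second pair $(H,\beta)$ we write $\Gamma',t',\vec H,Y,\vec Y,\nu$ in place of $\Gamma,t,\vec G,X,\vec X,\mu$.

The elements $\delta_g=u_g1_X$ and $S=u_t1_X$ satisfy relations (1) -- (3). The algebra $\Era$ is densely spanned by the elements $u_\gamma1_U$ for which $U$ and $\gamma U$ are balls in $X$. These are exactly the \emph{monomials} $\delta_aS^iS^{*j}\delta_b$, with $\gamma=at^{i-j}b$. Hence $\Era$ is a quotient of $\Ea$.

Replacing $\alpha$ by $\Ad g\circ\alpha$ amounts to replacing $t$ by $gt$ and $S$ by $\delta_gS$. This changes neither $\Gamma$ nor the system of balls. So equivalent pairs have isomorphic universal algebras and isomorphic reduced algebras.

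We will twice use the following fact. If $Z\le\Gamma$ is amenable and fixes $y\in\vec X$, then the covariant representation on $l^2(\Gamma/Z)$, with functions evaluated along the orbit of $y$, factors through the reduced crossed product.

\begin{Lemma}\label{simple}
If $\alpha$ is pure, then $\Era$ is simple and purely infinite, it is the only simple quotient of $\Ea$, and it is isomorphic to the image of $\Ea$ on $l^2(G)$.
\end{Lemma}

\paragraph{Proof:} An element of $\Gamma$ which fixes a ball pointwise lies in $\vec G$, and by purity $\vec G$ acts freely on the dense orbit of $o$. By Baire's theorem, the points $y\in X$ with trivial stabilizer are dense. For such $y$, let $a_nt^nX$ be the balls decreasing to $y$, with $a_n\in G$, and let $v_n=\delta_{a_n}S^n\in\Ea$.

For $x\in\Ea$ let $\hat x\in C(X)$ be the canonical expectation of its image in $\Era$. A monomial with $\gamma=1$ is the projection of a ball. If $\gamma\ne1$, then $\gamma$ moves all small balls around $y$ off themselves, and the relations give $v_n^*xv_n=0$ for large $n$. Since the monomials span a dense subspace of $\Ea$, we get $v_n^*xv_n\to\hat x(y)1$ for all $x$. The expectation is faithful on $\Era$. So if $x\ge0$ has non-zero image in $\Era$, some $v_n^*xv_n$ is invertible. This proves the first two assertions.

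The stabilizer of $o$ is $\langle t\rangle$, so $\Era$ is represented on $l^2(\Gamma o\cap X)=l^2(G)$. This is Hirshberg's representation, and it is faithful by simplicity. \qed

\begin{Lemma}\label{factor}
Let $(H,\beta)$ be any pair. If $\Erb$ is simple, then $N_\beta$ is a $\mathrm{II}_1$ factor, and $M_\beta\cong\vec M_\beta$ is a factor of type $\mathrm{III}_{1/[H:\beta(H)]}$.
\end{Lemma}

\paragraph{Proof:} Suppose $\sum x_hu_h$ is central in $N_\beta$ and $x_h\ne0$ for some $h\ne1$. Then $h$ has a finite conjugacy class, and $x_h$ is supported on the fixed set of $h$. Moreover $x_h$ is invariant under the centralizer of $h$, whose closure in $\bar H$ is open. So $x_h$ is locally constant, and $h$ fixes a ball $U\subseteq Y$ pointwise.

Let $Z$ be the group of elements of $\vec H$ which commute with a finite index subgroup of $H$. It contains $h$. It is normal in $\Gamma'$, since $\Gamma'$ commensurates $H$. It is amenable, since each of its finitely generated subgroups has center of finite index. Pick $y\in U$, with stabilizer $Z_y$ in $Z$. If $\gamma y\in U$ then $\gamma^{-1}h\gamma\in Z_y$. So the representation on $l^2(\Gamma'/Z_y)$ kills the non-zero element $(u_h-1)1_U$, but not $1_Y$. This contradicts simplicity.

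The center of $N_\beta$ is therefore $L^\infty(Y)^H=\C$. Thus $\vec N_\beta$ is a $\mathrm{II}_\infty$ factor, and $\vec M_\beta$ is its crossed product by an automorphism which scales the trace by $1/[H:\beta(H)]$. Now apply \cite[Th\'eor\`eme 4.4.1]{connes73}. \qed

\section{The Weak Closure}

\begin{Def}\label{gap}
$(G,\alpha)$ has \term{spectral gap} if the representation of $G$ on
\[ (L^2(X)\ominus\C)\oplus l^2(\Gamma\setminus\{1\}), \]
where $G$ acts on $\Gamma$ by conjugation, has no almost invariant vectors.
\end{Def}

\begin{Thm}\label{closure}
Suppose $\alpha$ is pure, $G$ is weakly amenable and $(G,\alpha)$ has spectral gap. Let $(H,\beta)$ be any pair.
\begin{enumerate}
\item Every isomorphism $\Era\to\Erb$ extends to an isomorphism $M_\alpha\to M_\beta$.
\item If $\Era\otimes\K\cong\Erb\otimes\K$, then $M_\alpha\cong M_\beta$.
\item If $\Era\otimes O_2\cong\Erb\otimes O_2$ and $(H,\beta)$ has spectral gap, then $M_\alpha\cong M_\beta$.
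\end{enumerate}
\end{Thm}

The proof rests on two lemmas, for which we recall two results. First, $G$ is weakly amenable if and only if $\Cs_r(G)$ has the completely bounded approximation property (CBAP). In that case the approximating maps can be taken to be finitely supported multipliers, which are uniformly completely bounded on $LG$ (Haagerup; see \cite[Section 12.3]{bo}). Second, a von Neumann subalgebra which is the range of a completely bounded projection is the range of a conditional expectation (\cite{cs}; the semifinite case is in \cite{pisier}).

It is known that these give, for weakly amenable $G$, a unital completely positive (u.c.p.)\ map
\[ \Psi:LG\to\Cs_r(G)^{**} \]
which is the identity on $\Cs_r(G)$ (cf.\ \cite[Section 13.3]{bo}). Indeed, a point-weak$^*$ cluster point of the multipliers extends to a completely bounded projection of $(LG)^{**}$ onto $\Cs_r(G)^{**}$. We replace it by a conditional expectation and restrict to $LG$.

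\begin{Lemma}\label{weakexp}
For any pair $(G,\alpha)$, the algebra $\Era$ has the CBAP if and only if $G$ is weakly amenable. In that case, for every nuclear $D\subseteq B(\Hi)$ there is a contraction $M_\alpha\ovt B(\Hi)\to(\Era\otimes D)^{**}$ which is the identity on $\Era\otimes D$.
\end{Lemma}

\paragraph{Proof:} Let $\mathbb E:M_\alpha\to LG$ be the expectation onto $N_\alpha$ followed by integration over $X$. It maps $\Era$ onto $\Cs_r(G)$, so the CBAP passes from $\Era$ to $\Cs_r(G)$.

Fix $n$, and let $\mathcal T_n$ be the finite set of isometries $\delta_rS^k$, where $n\le k<2n$ and $r$ runs over representatives of $G/\alpha^k(G)$. For a completely bounded map $\phi:LG\to\Cs_r(G)^{**}$ define
\[ \Phi_{n,\phi}:M_\alpha\to(\Era)^{**},\qquad\Phi_{n,\phi}(x)=\frac1n\sum_{T,T'\in\mathcal T_n}T\,\phi\big(\mathbb E(T^*xT')\big)\,T'^*. \]
The maps $x\mapsto[\mathbb E(T^*xT')]$ and $[y_{T,T'}]\mapsto\frac1n\sum Ty_{T,T'}T'^*$ are u.c.p. Hence $\|\Phi_{n,\phi}\|_{cb}\le\|\phi\|_{cb}$, and $\Phi_{n,\phi}$ is u.c.p.\ if $\phi$ is.

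Let $x=\delta_aS^iS^{*j}\delta_b$ with $i,j\le n$, and let $T=\delta_rS^k$, $T'=\delta_{r'}S^l$. If $k-l\ne i-j$ then $\mathbb E(T^*xT')=0$. If $k-l=i-j$ then $T^*xT'$ is $0$ or some $\delta_g$, and the sum of $TT^*xT'T'^*$ over $r,r'$ is $x$. So when $\phi$ is the identity on $\Cs_r(G)$,
\[ \Phi_{n,\phi}(x)=\Big(1-\frac{|i-j|}{n}\Big)x. \]
Now let $G$ be weakly amenable. Letting $\phi$ run over the multipliers, and then letting $n\to\infty$, gives the CBAP for $\Era$. A cluster point $\Phi$ of the maps $\Phi_{n,\Psi}$ is u.c.p.\ and is the identity on $\Era$.

Finally, approximate $\mathrm{id}_D$ by compositions $\sigma'\sigma$ of completely positive contractions $\sigma:D\to M_k(\C)$ and $\sigma':M_k(\C)\to D$. By Arveson's theorem and the pointwise density of normal maps, we may take $\sigma$ to be defined and normal on $B(\Hi)$. Any cluster point of the maps $(\mathrm{id}\otimes\sigma')^{**}\circ(\Phi\otimes\mathrm{id})\circ(\mathrm{id}\otimes\sigma)$ is the required contraction. \qed

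\medskip

If a $\Cs$-algebra $C$ is weakly dense in a von Neumann algebra $M$, then $C\odot C^{op}$ acts on the standard Hilbert space $L^2(M)$ by left and right multiplication. Denote the resulting operator norm by $\|\cdot\|_M$. The next lemma is a $\Cs$-algebraic variant of the relation between conditional expectations and weak containment in the appendix of \cite{bmo}.

\begin{Lemma}\label{dominate}
Let $C$ be weakly dense in both $M$ and $N$. If there is a contraction $\Phi:M\to N$ which is the identity on $C$, then $\|\cdot\|_N\le\|\cdot\|_M$.
\end{Lemma}

\paragraph{Proof:} By local reflexivity, there are an ultrafilter $\mathcal U$ and a linear isometry $j:M^*\to(M_*)_{\mathcal U}$ such that the weak$^*$ limit of $j(\omega)$ is $\omega$ for all $\omega$ (\cite[Proposition 6.7]{heinrich}). The dual $\M$ of $(M_*)_{\mathcal U}$ is a von Neumann algebra which contains $M$ as the $\Cs$-subalgebra of constant families, and $L^2(\M)=L^2(M)_{\mathcal U}$ as $M$-bimodules (\cite{raynaud}). So $C\odot C^{op}$ acts on $L^2(\M)$ with norm $\|\cdot\|_M$, and it is enough to embed the $C$-bimodule $L^2(N)$ in $L^2(\M)$.

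The adjoint of the map $N_*\ni\omega\mapsto j(\omega\circ\Phi)$ is a normal contraction $P:\M\to N$ which is the identity on $C$. On the weak closure $\mathcal A$ of $C$ in $\M$, it is therefore a normal $*$-homomorphism onto $N$. So it identifies $N$ with $z\mathcal A$ for a central projection $z$ of $\mathcal A$. Then $P:z\M z\to z\mathcal A$ is a normal projection of norm one, hence a conditional expectation. Its support $e\le z$ commutes with $\mathcal A$, and $e\mathcal A\cong N$ is the range of a faithful normal expectation on $e\M e$. This gives inclusions of $C$-bimodules $L^2(N)\subseteq L^2(e\M e)\subseteq L^2(\M)$. \qed

\medskip

The remaining step follows the idea of \cite[Proposition 3.2]{bmo}.

\paragraph{Proof of the Theorem:} Let $\mathcal C_\alpha$ be the $\Cs$-algebra generated on $L^2(M_\alpha)$ by left and right multiplication by $\Era$. We first check that it contains the compact operators. The space $L^2(M_\alpha)$ is the $L^2$ space of $\{(\gamma,x)\;|\;x,\gamma x\in X\}$, and conjugation by $\delta_g$ is the unitary $w_g\in\mathcal C_\alpha$ induced by $(\gamma,x)\mapsto(g\gamma g^{-1},gx)$. Almost invariant vectors $\xi$ supported on $\gamma\ne1$ would give almost invariant vectors $\gamma\mapsto\|\xi(\gamma,\cdot)\|$ in $l^2(\Gamma\setminus\{1\})$. So by spectral gap, for some finite $F\subseteq G$ the operator $\sum_{g\in F}|1-w_g|^2$ has $0$ as an isolated eigenvalue of multiplicity one. The corresponding eigenvector $\hat1$ is cyclic for $\Era$. Hence $\mathcal C_\alpha\supseteq\K(L^2(M_\alpha))$.

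Let $D$ be $\C$, $\K$ or $O_2$, acting irreducibly on $\Hi$, and identify $C=\Era\otimes D$ with $\Erb\otimes D$ through the given isomorphism. Then $\Erb$ is simple, so $M_\beta$ is a factor. Also $\Erb$ has the CBAP, being completely complemented in $C$, so $H$ is weakly amenable. The algebra $C$ is weakly dense in both $\M_\alpha=M_\alpha\ovt B(\Hi)$ and $\M_\beta=M_\beta\ovt B(\Hi)$. Composing the maps of Lemma \ref{weakexp} with the normal surjections from $C^{**}$, we get contractions between $\M_\alpha$ and $\M_\beta$ in both directions which are the identity on $C$. By Lemma \ref{dominate}, the two norms on $C\odot C^{op}$ agree.

So $\mathcal C_\alpha\otimes D\otimes D^{op}$ acts faithfully on $L^2(\M_\beta)$. Consider its ideal $\K(L^2(M_\alpha))\otimes D\otimes D^{op}$. The essential subspace of this ideal is non-zero and is invariant under left and right multiplication by $\M_\beta$. Since $\M_\beta$ is a factor, it is the whole space. By the representation theory of the compact operators,
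\[ L^2(\M_\beta)\cong L^2(M_\alpha)\otimes\Hi', \]
with $a\otimes x\in C$ acting on the left as $a\otimes\sigma(x)$ for a non-degenerate representation $\sigma$ of $D$. The identity of $C$ therefore extends to an isomorphism $\M_\beta\cong M_\alpha\ovt\sigma(D)''$.

For $D=\C$ this is (1). For $D=\K$ it gives (2), as both factors have type III. In case (3), the first paragraph applies to $\beta$ too, so $\M_\beta\cong M_\beta$ is a full factor (see \cite[Section 2]{bmo}). Its tensor factor $\sigma(O_2)''$ is then full and injective, hence of type I. \qed

\section{The Diagonal Subalgebra}

\textbf{In this section we assume that $(G,\alpha)$ satisfies the following conditions.}
\begin{enumerate}
\item[(A)] $\alpha$ is pure, $\Gamma$ is a torsion free subgroup of a hyperbolic group, and $\Gamma$ acts essentially freely on $(\vec X,\mu)$.
\item[(B)] There are a finite set $F\subseteq G$ and a constant $\kappa$ such that, for every vector $\xi$ in every continuous unitary representation of $\bar G$,
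\[ \sup_{k\in\bar G}\|k\xi-\xi\|\le\kappa\max_{g\in F}\|g\xi-\xi\|. \]
\item[(C)] Every orbit of $\bar G$ in $X\times X$, other than the diagonal, is open.
\end{enumerate}
By (A), $G$ is weakly amenable and bi-exact (see \cite[Section 2]{pv}). It is not amenable, since otherwise $\Gamma$ would be amenable and hence cyclic. Non-trivial elements of $\Gamma$ have cyclic centralizers, so $l^2(\Gamma\setminus\{1\})$ is weakly contained in the regular representation of $G$. Together with (B), this gives spectral gap. Thus Theorem \ref{closure} applies.

\begin{Thm}\label{oe}
Suppose $\Erb$ is simple and $M_\alpha\cong M_\beta$. Then $[H:\beta(H)]=d$, the action of $\Gamma'$ on $\vec Y$ is essentially free, and there is an orbit equivalence between $\Gamma\curvearrowright\vec X$ and $\Gamma'\curvearrowright\vec Y$ which carries $\mu$ to a multiple of $\nu$.
\end{Thm}

Even a pure endomorphism is only known to act \emph{topologically} freely, so we may not assume that $L^\infty(Y)$ is maximal abelian. The following lemma deals with this.

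\begin{Lemma}\label{inj}
Let $\pi:X\to Y$ be a Borel map whose fibers are null, such that $\pi(gx)\in H\pi(x)$ for all $g\in G$ and almost all $x$. Then every non-null set $E\subseteq X$ has a non-null subset on which $\pi$ is injective.
\end{Lemma}

\paragraph{Proof:} For a Borel map $f$ on $X$, let $\mu=\int\mu_y\,df_*\mu(y)$ be the disintegration over $f$, and put $\omega(f)=\int\mu_y\times\mu_y\,df_*\mu(y)$. Suppose $f=f'$ on a set $W$ of measure $1-\epsilon$. The same construction for $\mu|_W$ gives a measure of mass at most $1$. It dominates the restrictions of $\omega(f)$ and $\omega(f')$ to $W\times W$, and these have mass at least $1-2\epsilon$. So in total variation norm,
\begin{equation}\label{tv}
\|\omega(f)-\omega(f')\|\le8\epsilon.
\end{equation}

Let $q_n:X\to G/\alpha^n(G)$ be the projection, $f_n=(\pi,q_n)$ and $\omega_n=\omega(f_n)$. Given $g\in G$, write $\pi(gx)=h(x)\pi(x)$ with $h:X\to H$ Borel. Outside a set whose measure tends to $0$ as $n\to\infty$, the function $h$ agrees with a function of $q_n$. There $f_n\circ g$ agrees with the composition of $f_n$ and a homeomorphism of $Y\times G/\alpha^n(G)$. By (\ref{tv}), $\|g_*\omega_n-\omega_n\|\to0$.

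Apply (B) to the square roots of the images of $\omega_n$ in the finite sets $(G/\alpha^j(G))^2$. For probability vectors we have $\|\sqrt a-\sqrt b\|_2^2\le\|a-b\|_1\le2\|\sqrt a-\sqrt b\|_2$. Taking the supremum over $j$ gives
\[ \sup_{k\in\bar G}\|k_*\omega_n-\omega_n\|\le2\kappa\max_{g\in F}\|g_*\omega_n-\omega_n\|^{1/2}\to0. \]
So $\|\omega_n-\bar\omega_n\|\to0$, where $\bar\omega_n$ is the average of $\omega_n$ over $\bar G$. By (C), off the diagonal $\bar\omega_n$ is absolutely continuous with respect to $\mu\times\mu$. But $\omega_n$ lives on $\{(x,x')\;|\;\pi(x)=\pi(x')\}$, which is $\mu\times\mu$-null. Hence the $\omega_n$-measure of the diagonal tends to $1$.

Let $W_n$ be the set of points which have conditional measure greater than $1/2$ in their fiber of $f_n$. We have shown that $\mu(W_n)\to1$, and $f_n$ is injective on $W_n$. For large $n$, the intersection of $E\cap W_n$ with a suitable fiber of $q_n$ is the required set. \qed

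\paragraph{Proof of the Theorem:} By Lemma \ref{factor} the indices agree and $\vec M_\alpha\cong\vec M_\beta$. In a $\mathrm{III}_{1/d}$ factor, any two generalized traces are proportional up to an inner automorphism (\cite[Th\'eor\`eme 4.3.2]{connes73}). Here $\vec N_\alpha$ and $\vec N_\beta$ are centralizers of generalized traces. So we may identify $\vec M_\alpha=\vec M_\beta$ in such a way that $\vec N_\alpha=\vec N_\beta$. Conjugating by a power of $u_t$ and a unitary of $\vec N_\alpha$, we may also assume that $q=1_Y\le1_X$. Then $N_\beta=qN_\alpha q$. Put $A=L^\infty(X)$ and $B=L^\infty(Y)$.

We use the theorem of Popa and Vaes \cite[Theorem 1.4]{pv} in the following form. Let $G$ be weakly amenable and bi-exact, and let $B\subseteq q(A\rtimes G)q$ be an abelian subalgebra whose normalizer generates a non-amenable algebra. Then there are a normal $*$-homomorphism $\psi:B\to A$, not necessarily unital, and a non-zero partial isometry $v\in(A\rtimes G)q$ with $vb=\psi(b)v$ for all $b\in B$.

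This applies, since $B$ is regular in $N_\beta$. The projection $vv^*$ lies in the finite algebra $\psi(B)'\cap N_\alpha$, in which $A$ is maximal abelian, so it is equivalent there to a projection of $A$ (see \cite[Appendix F]{bo}). We may thus assume $vv^*=1_E$ for some $E\subseteq X$. Then $vbv^*=b\circ\pi$ for a Borel map $\pi:E\to Y$ with $\pi_*\mu\ll\nu$.

Fix $g\in G$. Let $W=E\cap g^{-1}E$, and write $z=v^*u_g1_Wv\in N_\beta$ as $\sum_{h\in H}u_hz_h$ with $z_h\in B$. Computing $\Tr(z^*bzb')$ in two ways, we get a constant $c>0$ such that for all $b,b'\in C(Y)$,
\[ \int_Wb(\pi(gx))\,b'(\pi(x))\,d\mu(x)=c\sum_h\int_Yb(hy)\,b'(y)\,|z_h(y)|^2\,d\nu(y). \]
So $\pi(gx)\in H\pi(x)$ for almost all $x\in W$. Enumerate $G$, starting with $1$, and extend $\pi$ to $X$ by $\pi(x)=\pi(gx)$, where $g$ is the first element with $gx\in E$. The extension satisfies the hypotheses of Lemma \ref{inj}. After shrinking $E$, and cutting down $v$ accordingly, $\pi$ is injective on $E$. That is, $vBv^*=A1_E$.

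Let $e=v^*v\in B'\cap N_\beta$. As $A$ is maximal abelian, $e(B'\cap N_\beta)e=Be$. Now $B'\cap N_\beta=\int^\oplus L(H_y)\,d\nu(y)$, where $H_y$ is the stabilizer of $y$. So $L(H_y)$ has a minimal projection for a non-null set of $y$, and for those $y$ the group $H_y$ is finite. By ergodicity, almost every $H_y$ is finite. The field $y\mapsto|H_y|^{-1}\sum_{h\in H_y}u_h$ is then a non-zero central projection in the factor $N_\beta$, so almost every $H_y$ is trivial. It follows that $\vec H$ acts essentially freely on $\vec Y$. The other elements of $\Gamma'$ rescale $\nu$, so their fixed sets are null too.

In particular $e=1_{E'}$ for some $E'\subseteq Y$. Now $\Ad v$ is an isomorphism between corners of $\vec M_\beta$ and $\vec M_\alpha$ which preserves the Cartan subalgebras. By \cite{fm}, $\pi$ is an isomorphism between the orbit relations of $\Gamma$ on $E$ and of $\Gamma'$ on $E'$. It scales measure by a constant, because $v\in\vec N_\alpha$. The groups $\vec G$ and $\vec H$ act ergodically and preserve infinite non-atomic measures. So $\vec X$ and $\vec Y$ can be partitioned into infinitely many piecewise $\vec G$-translates of $E$ and piecewise $\vec H$-translates of $E'$, respectively. Matching these extends $\pi$ to the required orbit equivalence. \qed

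\section{Recovering the Group}

A \emph{germ} from a group $L$ to a group $\Gamma'$ is a homomorphism to $\Gamma'$ from a finite index subgroup of $L$, where two are identified if they agree on a finite index subgroup. A \emph{germ map} $\theta$ from $\Gamma$ to $\Gamma'$ assigns to each Kazhdan subgroup $L\le\Gamma$ a germ $\theta_L$ from $L$ to $\Gamma'$, compatibly with restriction to smaller Kazhdan subgroups. Property (T) passes to quotients and to finite index subgroups, so germ maps can be composed. Let $\Germ(\Gamma)$ be the group of invertible germ maps from $\Gamma$ to itself. Conjugation gives a homomorphism $\Ad:\Gamma\to\Germ(\Gamma)$. We refer to \cite{bhv} for the facts we use about property (T).

\begin{Def}
$\Gamma$ is \term{germ rigid} if $\Ad$ is injective and there is a Kazhdan subgroup $\Lambda\le\Gamma$ such that the identity is the only $\theta\in\Germ(\Gamma)$ for which $\theta_\Lambda$ is the germ of the inclusion.
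\end{Def}

\begin{Thm}\label{conj}
Let $(G,\alpha)$ and $(H,\beta)$ be pairs whose actions on $\vec X$ and $\vec Y$ are essentially free, and orbit equivalent by a map which carries $\mu$ to a multiple of $\nu$. If $\Gamma$ is germ rigid, then there are an isomorphism $\Gamma\cong\Gamma'$ and an equivariant measure space isomorphism $\vec X\to\vec Y$ which carries $\mu$ to a multiple of $\nu$.
\end{Thm}

The plan is to map $\Gamma'$ into a group of symmetries of $\Gamma$, as Furman \cite{furman} did for lattices and Kida \cite{kida} for amalgams of rigid groups. We identify the two measure spaces, and define the cocycle $c:\Gamma\times\vec X\to\Gamma'$ by $\gamma x=c(\gamma,x)x$. Null sets are discarded freely. For a non-null set $E$ put
\[ R(E)=\{\gamma\in\Gamma\;|\;\mu(E\cap\gamma E)>0\}, \]
and define $R'(E)\subseteq\Gamma'$ in the same way. Both lemmas below also hold with the roles of $\Gamma$ and $\Gamma'$ exchanged.

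\begin{Lemma}\label{return}
$R(E)$ generates $\Gamma$ and meets every conjugacy class.
\end{Lemma}

\paragraph{Proof:} There are balls in which $E$ has density arbitrarily close to $1$, so there are $\gamma_n\in\Gamma$ with $\mu(X\setminus\gamma_nE)\to0$. For fixed $k\ge0$, every element of $Gt^k$ maps $X$ onto a subset of $X$ of measure $d^{-k}$. Hence $Gt^k\subseteq R(\gamma_nE)=\gamma_nR(E)\gamma_n^{-1}$ for large $n$. Now $G\cup Gt$ generates $\Gamma$, every element or its inverse is conjugate into some $Gt^k$ with $k\ge0$, and $R(E)$ is symmetric. \qed

\medskip

A \emph{chart} for a Kazhdan subgroup $L\le\Gamma$ consists of a non-null set $E$ and a homomorphism $\theta:L_0\to\Gamma'$, with $L_0$ of finite index in $L$, such that $c(\lambda,x)=\theta(\lambda)$ whenever $\lambda\in L_0$ and $x,\lambda x\in E$. The next lemma is a non-ergodic form of Ioana's cocycle superrigidity theorem for profinite actions \cite{ioana}, and we use his method.

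\begin{Lemma}\label{charts}
For every Kazhdan subgroup $L\le\Gamma$, countably many charts cover $\vec X$.
\end{Lemma}

\paragraph{Proof:} $L$ is finitely generated and $\chi(L)=0$. So for all large $j$ it lies in $t^{-j}Gt^j$, and acts on the ball $Z=t^{-j}X$ through a profinite group $K$. Normalize $\mu(Z)=1$. It suffices to cover all of $Z$ but measure $17\epsilon$, for any $0<\epsilon<1/6$.

For an open normal subgroup $K_0\le K$, let $\mu_z$ be the invariant probability measure on the orbit $K_0z$, and put $\omega=\int_Z\mu_z\times\mu_z\,d\mu(z)$. The group $L$ acts on $(Z\times Z,\omega)\times\Gamma'$, preserving measure, by
\[ \lambda(x,y,h)=(\lambda x,\lambda y,c(\lambda,x)hc(\lambda,y)^{-1}). \]
Let $\xi$ be the characteristic function of $\{h=1\}$. For each $\lambda$ we have $\|\lambda\xi-\xi\|^2=2\omega\{c(\lambda,x)\ne c(\lambda,y)\}$, and this tends to $0$ as $K_0$ shrinks. By property (T), we can fix $K_0$ and an $L$-invariant vector $\xi'$ with $\|\xi-\xi'\|^2<\epsilon^2$.

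Let $Z'$ be the set of $z$ for which $\|\xi-\xi'\|^2$, computed with $\mu_z\times\mu_z$ in place of $\omega$, is less than $\epsilon$. This set is $K_0$-invariant and has measure at least $1-\epsilon$. Let $L_0$ be the preimage of $K_0$ in $L$. It preserves each $\mu_z$, so for $z\in Z'$ and \emph{all} $\lambda\in L_0$,
\[ (\mu_z\times\mu_z)\{c(\lambda,x)\ne c(\lambda,y)\}<2\epsilon. \]
Thus $c(\lambda,\cdot)$ takes a single value $\theta^z(\lambda)$ outside a set of $\mu_z$-measure less than $2\epsilon$. Since $6\epsilon<1$, the cocycle identity shows that $\theta^z:L_0\to\Gamma'$ is a homomorphism. It depends only on $K_0z$.

Now let $L_0$ act on $Z'\times\Gamma'$ by $\lambda(x,h)=(\lambda x,c(\lambda,x)h\theta^x(\lambda)^{-1})$. The characteristic function $\zeta$ of $\{h=1\}$ satisfies $\|\lambda\zeta-\zeta\|^2\le4\epsilon$ for all $\lambda$. So the closed convex hull of its orbit contains an invariant vector $\zeta'$ with $\|\zeta-\zeta'\|^2\le4\epsilon$. Let $E$ be the set of $x\in Z'$ with $\|\zeta(x,\cdot)-\zeta'(x,\cdot)\|<1/2$. Then $\mu(Z'\setminus E)\le16\epsilon$. For $x\in E$, the identity is the only $h$ with $|\zeta'(x,h)|>1/2$. By invariance, $c(\lambda,x)=\theta^x(\lambda)$ whenever $x,\lambda x\in E$. As $L_0$ is finitely generated, $\theta^x$ takes countably many values, and these divide $E$ into charts. \qed

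\paragraph{Proof of the Theorem:} We begin with an observation. If two homomorphisms on a Kazhdan subgroup $L$ agree on $L\cap R(E)$, for some non-null $E$, then they have the same germ. Indeed, we may assume that $E$ lies in an $L$-invariant ball. The translates of $E$ by elements of distinct cosets of the equalizer are disjoint, so there are finitely many cosets.

Therefore two charts for $L$ with non-null intersection have the same germ. A chart for $L$ restricts to a chart for any Kazhdan subgroup of $L$, and $\Gamma$ has countably many Kazhdan subgroups. So for almost every $x$, the charts containing $x$ define a germ map $\theta_x$ from $\Gamma$ to $\Gamma'$. In the same way we get a germ map $\theta'_x$ from $\Gamma'$ to $\Gamma$. If $(E,\theta)$ is a chart for $L$ and $(E,\theta')$ is a chart for $\theta(L_0)$, then $\theta'\theta(\lambda)=\lambda$ for all $\lambda\in R(E)$ in its domain. By the observation and by symmetry, $\theta_x$ and $\theta'_x$ are mutually inverse.

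If $(E,\theta)$ is a chart for $L$ and $c(\gamma,\cdot)=\gamma'$ on $E$, then $(\gamma E,\Ad\gamma'\circ\theta\circ\Ad\gamma^{-1})$ is a chart for $\gamma L\gamma^{-1}$. Hence
\begin{equation}\label{equiv}
\theta_{\gamma x}\circ\Ad\gamma=\Ad c(\gamma,x)\circ\theta_x.
\end{equation}
Let $E$ be the domain of a chart for $\Lambda$. For $x,y\in E$, the element $\theta_y^{-1}\theta_x$ of $\Germ(\Gamma)$ is trivial on $\Lambda$, hence trivial. So $\theta_x$ has a constant value $\theta$ on $E$. Define a homomorphism
\[ \psi:\Gamma'\to\Germ(\Gamma),\qquad\psi(\gamma')=\theta^{-1}\circ\Ad\gamma'\circ\theta. \]
By (\ref{equiv}), $\psi(c(\gamma,x))=\Ad\gamma$ whenever $x,\gamma x\in E$. It follows that $\psi(R'(E))=\Ad R(E)$ and that $R'(E)\cap\ker\psi=\{1\}$. By Lemma \ref{return}, $\psi$ is an isomorphism onto $\Ad\Gamma\cong\Gamma$.

Let $\varphi:\Gamma\to\Gamma'$ be its inverse. For $x,y\in E$ we have $y=\gamma x$ if and only if $y=\varphi(\gamma)x$. By ergodicity, the formula $\gamma x\mapsto\varphi(\gamma)x$, for $x\in E$ and $\gamma\in\Gamma$, defines an equivariant bijection between conull sets. It preserves $\mu$, because $\gamma$ and $\varphi(\gamma)$ rescale $\mu$ by the same factor for $\gamma$ in the generating set $R(E)$. \qed

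\section{A $p$-adic Construction}\label{s:ex}

We now construct pairs which satisfy (A) -- (C) and have germ rigid $\Gamma$. The construction is a form of bending along a totally geodesic subspace (cf.\ \cite{jm}). Amalgams and HNN extensions of lattices in $Sp(n,1)$ were used for another purpose in \cite{cst}.

\subsection{The Group $\Gamma$}

Let $Q$ be the division algebra of Hamilton quaternions with coefficients in $\Q(\sqrt2)$, and let $\mathfrak o$ be the subring with coefficients in $\Z[\sqrt2]$. Let $\mathbf U$ be the unitary group of the hermitian form
\[ \langle x,y\rangle=-\sqrt2\,\bar x_0y_0+\bar x_1y_1+\cdots+\bar x_4y_4 \]
on $Q^5$, which has standard basis $e_0,\dots,e_4$. The Galois conjugate form is positive definite. So $\Delta=\mathbf U\cap GL_5(\mathfrak o)$ is a cocompact arithmetic lattice in $Sp(4,1)$, and in particular a hyperbolic group.

For $m$ divisible by $4$, let $\Lambda(m)$ be the group of elements of $\Delta$ which fix $e_4$ and are congruent to $1$ modulo $m$. Let $\Sigma(m)\le\Lambda(m)$ consist of those which also fix $e_3$. These are torsion free cocompact lattices in $Sp(3,1)$ and $Sp(2,1)$ respectively, so both are infinite Kazhdan groups.

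$\Lambda(m)$ acts on the quaternionic hyperbolic space $\mathbf H^3$ of negative lines in $e_4^\perp$, and $\Sigma(m)$ acts cocompactly on the hyperplane $\Pi=\{y_3=0\}$. We recall the distance formulas
\[ \sinh\dist([y],\Pi)=\frac{|y_3|}{\sqrt{-\langle y,y\rangle}},\qquad\cosh\dist(\Pi,\lambda\Pi)=|\langle e_3,\lambda e_3\rangle|. \]
The second holds when its right side exceeds $1$, and the two hyperplanes then have a unique common perpendicular.

\begin{Claim}\label{far}
If $\lambda\in\Lambda(m)\setminus\Sigma(m)$, then $\cosh\dist(\Pi,\lambda\Pi)\ge m^2/2-1$. In particular $\dist(\Pi,\lambda\Pi)>2$.
\end{Claim}

\paragraph{Proof:} Let $a=\langle e_3,\lambda e_3\rangle\in1+m\mathfrak o$, with Galois conjugate $a'$. Since the conjugate form is definite and $\lambda e_3\ne e_3$, we have $|a'|\le1$ and $a'\ne1$. The number $|a-1|^2/m^2$ is a non-zero element of $\Z[\sqrt2]$, so $|a-1|\,|a'-1|\ge m^2$. Hence $|a|\ge m^2/2-1$. \qed

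\medskip

Let $z\in\Delta$ be the matrix which exchanges $e_3$ and $e_4$. Choose $\eta\in\Lambda(4)$ so that, with $t=\eta z$,
\begin{equation}\label{cyclic}
e_4,\;te_4,\;t^2e_4,\;t^3e_4,\;t^4e_4\quad\mbox{is a basis of }Q^5.
\end{equation}
This is possible, because (\ref{cyclic}) is a Zariski open condition on the stabilizer of $e_4$, in which $\Lambda(4)$ is Zariski dense. The condition is not empty: in the compact real form it holds for an element which permutes the lines through $e_3,e_0,e_1,e_2$ cyclically.

By (\ref{cyclic}), $\eta\notin\Sigma(4)$, so $\ell=\dist(\Pi,\eta\Pi)>0$. Fix $m$ with $m^2/2-1>\cosh2\ell$, and put
\[ \Lambda=\Lambda(m),\qquad\Sigma=\Sigma(m),\qquad\Gamma=\langle\Lambda,t\rangle\le\Delta. \]
Note that $\eta$ normalizes $\Lambda$. Distinct hyperplanes in the orbit $\Lambda\Pi$ are more than $2\ell$ apart, and the same holds in $\Lambda\eta\Pi=\eta\Lambda\Pi$. In particular these two orbits are distinct.

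\begin{Lemma}\label{hnn}
$\Gamma$ is the HNN extension $\langle\Lambda,t\;|\;t\sigma t^{-1}=\eta\sigma\eta^{-1},\;\sigma\in\Sigma\rangle$. In particular it is torsion free.
\end{Lemma}

\paragraph{Proof:} The relations hold because $z$ commutes with $\Sigma$. We must show that a cyclically reduced word $t^{\pm1}\lambda_1\cdots t^{\pm1}\lambda_n$, $n\ge1$, is non-trivial in $\Delta$. After substituting $t=\eta z$, it is conjugate to $zg_1\cdots zg_n$, where each $g_i$ is one of
\[ \lambda_i\eta,\qquad\eta^{-1}\lambda_i,\qquad\lambda_i\;\;(\lambda_i\notin\Sigma),\qquad\eta^{-1}\lambda_i\eta\;\;(\lambda_i\notin\eta\Sigma\eta^{-1}). \]
All of these lie in $\Lambda(4)\setminus\Sigma(4)$.

For an isotropic vector $x$ with real quaternion entries and $x_4\ne0$, put $s(x)=|x_3|/|x_4|$. Then $s(x)=\sinh\dist([y],\Pi)$, where $y=x-e_4x_4$. If $s(x)\le1$, then $\dist([y],\Pi)<1$. By Claim \ref{far}, $\dist(g_i[y],\Pi)>1$, so $s(g_ix)>1$ and $s(zg_ix)<1$. The word therefore takes a vector with $s=1$ to one with $s<1$. \qed

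\begin{Lemma}\label{rigid}
$\Gamma$ is germ rigid.
\end{Lemma}

\paragraph{Proof:} Centralizers of non-trivial elements of $\Gamma$ are cyclic, so $\Ad$ is injective.

Let $\mathcal P=\Lambda\Pi\cup\Lambda\eta\Pi$. We first show that an isometry $r$ of $\mathbf H^3$ which preserves $\mathcal P$, and fixes one of its members pointwise, is trivial. The argument is the same for both orbits, so suppose that $r$ fixes $\Pi$ pointwise. Then $r\eta\Pi$ is at distance $\ell$ from $\Pi$, so it is not in $\Lambda\Pi$. It is at distance at most $2\ell$ from $\eta\Pi$, so it equals $\eta\Pi$. Hence $r$ fixes the common perpendicular of $\Pi$ and $\eta\Pi$ pointwise. But the isometry group of $\mathbf H^3$ is $PSp(3,1)$, and the pointwise stabilizer of $\Pi$ consists of the matrices $\mathrm{diag}(1,1,1,u)$, which act freely outside $\Pi$. So $r=1$.

Consider the Bass--Serre tree of $\Gamma$, with vertex groups $\Lambda_v$. The edges at the base vertex correspond to the members of $\mathcal P$, and the edge groups are their stabilizers in $\Lambda$. Two distinct members have trivial common stabilizer, since it fixes their common perpendicular. So for $v\ne w$, the group $\Lambda_v\cap\Lambda_w$ is an infinite Kazhdan group of infinite index in $\Lambda_v$ if $v,w$ are adjacent, and is trivial otherwise. Every Kazhdan subgroup of $\Gamma$ fixes a vertex. Thus the vertices correspond to the maximal commensurability classes of Kazhdan subgroups, ordered by virtual inclusion. Any $\theta\in\Germ(\Gamma)$ preserves this order. So it induces an automorphism of the tree, and carries vertex and edge groups to the corresponding ones, up to commensurability.

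Suppose $\theta$ is trivial on $\Lambda_v$, and let $w$ be adjacent to $v$. Then $\theta$ is trivial on $\Lambda_v\cap\Lambda_w$, which is virtually contained in no third vertex group. So $\theta$ fixes $w$. Conjugating, we may assume $\Lambda_w=\Lambda$. Then $\theta_\Lambda$ is an isomorphism between finite index subgroups of $\Lambda$, and by Mostow's theorem \cite{mostow} it is conjugation by an isometry $r$ of $\mathbf H^3$. This isometry permutes the limit sets of the edge groups, so it preserves $\mathcal P$. It centralizes a finite index subgroup of one edge group, so it fixes the corresponding hyperplane pointwise. Hence $r=1$.

By induction, if $\theta$ is trivial on $\Lambda$ then it is trivial on every vertex group, and therefore on every Kazhdan subgroup. \qed

\subsection{The Endomorphisms}

By Lemma \ref{hnn} there is a homomorphism $\chi:\Gamma\to\Z$ with $\chi(t)=1$ and $\chi(\Lambda)=0$. Its kernel $\vec G$ contains $\Lambda$ and $t^{-1}\Lambda t=z\Lambda z$. These are Zariski dense in the stabilizers of $e_4$ and of $e_3$, which together generate $\mathbf U$. So $\vec G$ is Zariski dense in $\mathbf U$, and its $\Z[\sqrt2]$-span has finite index in $M_5(\mathfrak o)$.

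Fix a prime $p\equiv1\pmod8$ which does not divide this index. Choose a square root of $2$ in $\Z_p$ and an isomorphism $\mathfrak o\otimes_{\Z[\sqrt2]}\Z_p\cong M_2(\Z_p)$. We get an embedding $\rho:M_5(\mathfrak o)\to M_{10}(\Z_p)$, under which $\mathbf U(\Q_p)$ is the symplectic group of $V=\Q_p^{10}$. Let $K$ be the closure of $\rho(\vec G)$. Its Lie algebra is non-zero and is normalized by a Zariski dense subgroup, so $K$ is open in $Sp_{10}(\Q_p)$. By the choice of $p$, it spans $M_{10}(\Z_p)$ over $\Z_p$. Consequently, with $X=\Z_p^{10}$,
\begin{equation}\label{lattices}
\mbox{the closed $K$-invariant subgroups of $V$ are $0$, $V$ and $p^jX$, $j\in\Z$.}
\end{equation}

Let $b$ be the last standard basis vector of $V$. Let $\tau\in p\Z_p^\times$ be transcendental over the countable field $k$ generated by the matrix entries of $\rho(\Gamma)$. Since $\rho(\Sigma)$ fixes $b$, Lemma \ref{hnn} shows that
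\[ \lambda\cdot x=\rho(\lambda)x\quad(\lambda\in\Lambda),\qquad t\cdot x=\tau\rho(t)(x+b) \]
defines an action of $\Gamma$ on $V$. It has the form $\gamma\cdot x=\tau^{\chi(\gamma)}\rho(\gamma)x+b_\gamma(\tau)$, where $b_\gamma$ is a Laurent polynomial with coefficients in $k^{10}$. The pair associated to $\tau$ is
\[ G=\{g\in\vec G\;|\;g\cdot X=X\},\qquad\alpha(g)=tgt^{-1}. \]

\begin{Lemma}\label{example}
The closure of $\vec G$ in the affine group is $V\rtimes K$. The map $\alpha$ is an endomorphism of $G$ of index $p^{10}$, its action $\Gamma\curvearrowright\vec X$ is the above action on $V$, and conditions (A) -- (C) hold.
\end{Lemma}

\paragraph{Proof:} The fixed point of $t$ is
\[ o=\sum_{j\ge1}\tau^j\rho(t)^jb=(1-\tau\rho(t))^{-1}\tau\rho(t)b\in X. \]
Suppose $g\in\vec G$ fixes $o$. Then $(1-\rho(g))o=b_g(\tau)$, and since $\tau$ is transcendental this is an identity of rational functions. Comparing expansions gives $\rho((1-g)t^j)b=0$ for all large $j$. So the entries in the last column of $(1-g)t^j$ have singular images in $M_2(\Q_p)$. As $Q$ is a division algebra, they vanish. Thus $g$ fixes $t^je_4$ for all large $j$, and $g=1$ by (\ref{cyclic}).

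Take $o$ as origin, and write $g\in\vec G$ as $(v_g,\rho(g))\in V\rtimes K$. Along a sequence $j\to\infty$ with $\rho(t)^j\to1$, we have $t^jgt^{-j}\to(0,\rho(g))$. So the closure of $\vec G$ contains $K$ and the translations $v_g$, which are non-zero for $g\ne1$. Its translation subgroup is normalized by $K$ and by $t$, so it is $V$ by (\ref{lattices}).

It follows that $\vec G$ acts by isometries, and transitively on the balls of each radius. For $n\in\Z$, the stabilizer in $\vec G$ of $t^n\cdot X=o+p^nX$ is $t^nGt^{-n}$. Each of these groups has index $p^{10}$ in the previous one, their union is $\vec G$, and their intersection is trivial. So $\alpha$ is a pure endomorphism of index $p^{10}$, $\Gamma$ is the group of Section \ref{s:red}, $\vec X=V$ with Haar measure, and $\bar G=X\rtimes K$. A non-trivial affine map has a null fixed set, so (A) holds. Condition (C) holds because $K$ is open in $Sp_{10}(\Q_p)$, which is transitive on $V\setminus\{0\}$.

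For (B), note that $\Lambda\le G$. The Lie algebras of the closures of the $G$-conjugates of $\Lambda$ span an ideal of $V\rtimes\mathfrak{sp}_{10}$. This ideal is not contained in $V$, so it is everything. Hence for finitely many conjugates $\Lambda_1,\dots,\Lambda_n$, the product map $\bar\Lambda_1\times\cdots\times\bar\Lambda_n\to\bar G$ is a submersion at the identity. So $\bar G=F_0\bar\Lambda_1\cdots\bar\Lambda_n$ for a finite set $F_0\subseteq G$. By the triangle inequality, (B) holds with $F$ the union of $F_0$ and Kazhdan sets for the $\Lambda_i$. \qed

\paragraph{Proof of Theorem \ref{main}:} Let $(G,\alpha)$ be the pair associated to $\tau$. We saw in Section \ref{s:red} that (a) implies all the other conditions. If $\beta$ is pure and $\Ea\cong\Eb$, then (b) holds by Lemma \ref{simple}. In each of the remaining cases $\Erb$ is simple, and $M_\alpha\cong M_\beta$ by Theorem \ref{closure}. By Theorem \ref{oe}, Lemma \ref{rigid} and Theorem \ref{conj}, the indices agree and we may identify $\Gamma'\curvearrowright\vec Y$ with $\Gamma\curvearrowright V$ as measured actions. Then $\vec H=\vec G$, since both consist of the measure preserving elements.

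Now $Y$ is a subset of $V$ of finite positive measure, whose $\vec G$-translates are equal or disjoint up to null sets. The function $g\mapsto\mu(Y\cap gY)$ is continuous, so the same holds for its translates under $V\rtimes K$. The translations which preserve $Y$ therefore form an open subgroup $W\le V$, and $Y$ is a union of cosets of $W$. It is a single coset, since a translation taking one of these cosets to another must preserve $Y$. An element of $V\rtimes K$ which fixes a point of this coset must also preserve $Y$, so $W$ is $K$-invariant. By (\ref{lattices}), $Y$ is a ball.

$\Gamma$ is transitive on balls, so after conjugating the identification we may assume $Y=X$. Taking stabilizers gives $H=G$. The set $t'\cdot X$ is a ball in $X$ of measure $1/d$, so $t'\in GtG=Gt$. Thus $\beta=\Ad g\circ\alpha$ for some $g\in G$, which is (a).

It remains to count the pairs. An equivalence between the pairs associated to $\tau_1$ and $\tau_2$ gives an automorphism $\psi$ of $\Gamma$ with $\chi\psi=\chi$, and a $\psi$-equivariant isometry $f$ between the two actions on $V$. Then $f$ normalizes $V\rtimes K$. The translations are exactly the elements $u\in V\rtimes K$ with $\gamma^nu\gamma^{-n}\to1$, where $\gamma$ is any element with $\chi(\gamma)=1$. So $f$ normalizes $V$, and is affine. Comparing the determinants of the linear parts of $t$ and $\psi(t)$ gives $\tau_1^{10}=\tau_2^{10}$. There are continuum many choices of $\tau$, and hence continuum many inequivalent pairs. \qed

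\begin{Rmk}
In groupoid language, $\Era$ is the reduced algebra of the restriction of $\Gamma\ltimes\vec X$ to $X$. For our pairs, if $\Era$ and $\Erb$ are isomorphic at all, then there is an isomorphism which preserves the diagonal, the gauge action and the group. We do not claim that every isomorphism does so. We also do not know whether the statement about $O_2$ in Theorem \ref{main} holds without the assumption that $(H,\beta)$ has spectral gap. Without it, the proof of Theorem \ref{closure} gives only $M_\beta\cong M_\alpha\ovt R$ for some injective factor $R$.
\end{Rmk}

\end{document}
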